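\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\begin{document}
\title[Directed disjoint paths on surfaces]{A single exponential
  algorithm for directed disjoint paths on orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Consider $k$ pairs of terminals in a digraph of size $n$ embedded on
  an orientable surface of genus $g$.  Schrijver showed how to link
  the pairs by vertex disjoint directed paths in a time which is
  polynomial when $k$ and $g$ are fixed, but whose exponent grows with
  $k$.  Cygan, Marx, Pilipczuk and Pilipczuk removed $k$ from the
  exponent for planar digraphs, at the price of a doubly exponential
  factor.  We solve the problem in time $2^{\poly(k+g)}n^{2g+O(1)}$.
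  It is thus fixed-parameter tractable, with a single exponential
  dependence on $k$, on every fixed orientable surface.  On the way,
  we prove that $2^{\poly(k+g)}$ concentric cycles of alternating
  directions make a vertex redundant.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
The algorithm of Robertson and Seymour for $k$ disjoint paths in an
undirected graph~\cite{RS} deletes vertices which are surrounded by
many cycles.  A single exponential number of cycles suffices in the
plane~\cite{AKKLST} and, by a Theorem of Mazoit~\cite{Ma}, on every
surface.  See~\cite{CGKTW} for general graphs.  The planar bound has
been turned into a $2^{O(k^2)}n^{O(1)}$ algorithm~\cite{LMPSZ}, and
undirected graphs on surfaces are treated in~\cite{COW}.

Much less is known for digraphs, where the problem is NP-complete for
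two paths~\cite{FHW}.  Schrijver~\cite{Sc94,Sc15} gave a polynomial
algorithm for every fixed $k$ and every fixed surface, with an
exponent which grows with $k$.  Cygan, Marx, Pilipczuk and
Pilipczuk~\cite{CMPP} obtained the running time
$2^{2^{O(k^2)}}n^{O(1)}$ for planar digraphs.  They use a directed
redundant vertex Theorem whose proof relies on planarity.  For
positive genus, we know of no published version of that Theorem, and
of no published algorithm whose exponent is independent of $k$.

We give both, with single exponential bounds, for orientable surfaces.
Our starting point is the main idea of~\cite{Ma}.  Outside a disc, the
paths run in few strips.  Sort the strips by size.  If there is a
large gap, cut the thin strips, redraw the paths topologically with
few crossings, and realise the drawing in the thick strips.  In a
digraph, a thick strip may be one-way, and a topological drawing need
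not respect this.  We therefore use the gap argument twice: first with
a Theorem of Day and Manea on word equations~\cite{DM} to make the
one-way strips thin, and then, as in~\cite{Ma}, with a Theorem of
Geelen, Huynh and Richter~\cite{GHR}.

The resulting rerouting Theorem gives more than redundant vertices.
It shows that a cheapest solution stays close to a cheapest flow in
its homology class.  This leaves few isotopy classes for the solution,
and Schrijver's algorithm tests each of them.

Alternating cycles, their duality with curves of small alternation,
and the use of a reference to fix the winding in a ring come
from~\cite{CMPP}.  Face potentials and their lattice structure are
classical~\cite{KNK,CEN}, and Claim~\ref{cl:string} adapts the
stability of Reeb graphs~\cite{BGW}.  We do not remove $g$ from the
exponent of $n$, and we do not treat non-orientable surfaces.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
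\section{Statement of the Theorem}
Throughout, $\Sigma$ is a closed connected orientable surface with $g$
handles, and $D$ is a digraph with $n$ vertices and arcs, given with
an embedding in $\Sigma$.  Its paths and cycles are directed.  The
\emph{terminals} $s_1,t_1,\dots,s_k,t_k$ are distinct vertices.  A
\emph{solution} is a family of $k$ vertex disjoint paths, the $i$th
going from $s_i$ to $t_i$.  A vertex is \emph{redundant} if its
deletion does not change whether a solution exists.  We may assume
that $k\geq2$, that terminals have degree one, and that faces are
discs.  For the last property, add edges and split each of them into
two arcs pointing to its middle.

A number is \emph{small} if it is at most $2^{p(k+g)}$ for a
polynomial $p$ which does not depend on the instance.  Each such bound
below is computable from the preceding ones, and the algorithm uses
these bounds.

Curves are in general position.  For a family $X$ of oriented curves
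and an oriented curve $\gamma$, we denote by $X\cdot\gamma$ the signed
number of crossings.  On a simply connected domain which contains no
end of $X$, a \emph{height} of $X$ is a function which changes by
$X\cdot\gamma$ along every $\gamma$.  The \emph{oscillation} of a
function is the difference between its maximum and its minimum.  We
often use the following consequence of Euler's formula.
\begin{itemize}
\item[(E)] Take an orientable surface of genus at most $g$ with $b$
  boundary components and marked points in total.  Disjoint arcs or
  closed curves, none of which cuts off an unmarked disc, fall into
  $O(g+b)$ \emph{parallel classes}.  Two members of a class bound an
  unmarked strip or annulus.
\end{itemize}

A \emph{ring} is a sequence $C_1,\dots,C_t$ of disjoint cycles, its
\emph{rows}, such that
\begin{enumerate}[i.]
\item $C_1$ and $C_t$ bound a closed annulus without terminals;
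\item the rows go around this annulus and lie in it in this order;
\item consecutive rows go around it in opposite directions.
\end{enumerate}
We identify a ring with its annulus.  The points of $C_j$ have
\emph{depth} $j$, and those between $C_j$ and $C_{j+1}$ have depth
$j+1/2$.

We prove the following two Theorems.
\begin{theorem}\label{thm:main}
  There is a deterministic algorithm which finds a solution, or
  decides that there is none, in time $2^{\poly(k+g)}n^{2g+O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:red}
  There is a function $l(g,k)=2^{\poly(k+g)}$ with the following
  property.  If a ring with $t\geq l(g,k)$ rows lies in a disc without
  terminals bounded by $C_1$, then the vertices on or inside $C_t$ are
  redundant.
\end{theorem}

The function $l$ must be exponential in $k$, as one sees by replacing
each edge with two opposite arcs in the examples of~\cite{AKKLST}.

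%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From rectangles to rings}
Let $X$ be a family of $k$ disjoint simple curves, the $i$th oriented
from $s_i$ to $t_i$, and let $Q$ be a closed disc without terminals.
A \emph{rerouting} of $X$ in $Q$ is a set of disjoint oriented curves
in $Q$ which, together with some components of $X\setminus Q$ followed
in their own direction, again form such a family.  Both Theorems rest
on the next one, which we prove in Section~\ref{sec:strips}.

\begin{theorem}\label{thm:strips}
  There is a small number $N$ such that every $X$ has, in every $Q$, a
  rerouting with at most $N$ curves.
\end{theorem}

The disc $Q$ is a \emph{rectangle} for $X$ if $\bd(Q)$ is divided into
a bottom, a top and two sides so that every component of $X\cap Q$
joins the bottom and the top, in either direction.  These components
are the \emph{columns}.  We subdivide the arcs of $D$ where they cross
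$\bd(Q)$.  A \emph{rung} is a path of $D$ which crosses $Q$ from one
side to the other.

\begin{lemma}\label{lem:grid}
  Let $Q$ be a rectangle for a solution $L$.  Suppose that we are
  given disjoint rungs, and that either
  \begin{enumerate}[i.]
  \item there are $2N$ of them and their directions alternate, or
  \item there are $N$ in each direction and all columns have the same
    direction.
  \end{enumerate}
  Then the union of $L$ and the rungs contains a solution $L'$ which
  meets $Q$ in at most $N$ paths.  If $L'$ does not use an end of a
  column, then it uses no arc of this column between that end and the
  nearest rung.
\end{lemma}
\begin{proof}
  Take a rerouting with at most $N$ curves.  We first draw it in an
  ideal grid, with a vertical line for each column and a horizontal
  line for each rung, ordered and directed as in $Q$.  Each curve uses
  one horizontal line.  The curves with both ends on the bottom are
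  drawn innermost first, each using the lowest suitable line above
  those already used.  The top is treated symmetrically.  The other
  curves join the bottom and the top in an order preserving way.
  Going upwards, we shift those which must move to the right one at a
  time, starting with the rightmost, and symmetrically for those which
  must move to the left.  No two curves collide.  In the second case
  of the Lemma, all curves are of this last kind.

  The columns and the rungs cut $Q$ into regions.  Map each region to
  the face of the grid which has the same columns on its left and the
  same rungs below it.  For a path $\pi$ of our drawing, let $E_\pi$
  be the set of arcs whose two sides are mapped to different sides of
  $\pi$.  The regions around a vertex are mapped to faces around a
  single edge or crossing of the grid, so the sets $E_\pi$ are vertex
  disjoint.

  Every arc of $E_\pi$ has the left side of $\pi$ on its left.  This
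  is clear if the arc lies only on a column or only on a rung.  If it
  lies on both, its sides are mapped to two opposite faces at a
  crossing, and the diagonal through these faces separates the two
  entering edges from the two leaving ones, so it is true again.
  Hence $E_\pi$ is balanced at each vertex and meets $\bd(Q)$ only at
  the ends of $\pi$.  It thus contains a path between these ends.
  These paths give $L'$.
\end{proof}

Fix a family of disjoint rings.  A solution $L$ is \emph{tight} if
every solution contained in the union of $L$ and the rows uses all the
arcs of $L$ which lie on no row.  Below, a ring may be any sequence of
consecutive rows from the family.  A \emph{strand} of a ring is a
subpath of $L$ with ends on $C_1$ and $C_t$ which otherwise lies
between them.  A \emph{bump} is a subpath of $L$ in the ring which has
both ends on a row $C_j$ and otherwise lies on one side of $C_j$.  Its
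\emph{reach} is the number of other rows which it meets.

\begin{lemma}\label{lem:ring}
  There is a small number $h$ such that, for every tight solution $L$
  and every ring,
  \begin{enumerate}[i.]
  \item every bump has reach less than $h$;
  \item if $t\geq h$, there are at most $h$ strands;
  \item if $t\geq 4h$, the ring contains an annulus $\mathcal A$ which
    contains $C_{h+1}$, \dots, $C_{t-h}$, and in which $L$ consists of
    one crossing subpath of each strand.  Two distinct consecutive
    strands lie on different paths of $L$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  A \emph{bridge} is a subpath of a row which has its ends on $L$ and
  is otherwise disjoint from $L$.  No bridge leads from a vertex of a
  path of $L$ to a later vertex of the same path, since the shortcut
  would drop an arc which lies on no row.

  Let $U$ be $\Sigma$ cut along $L$.  Each path gives a boundary
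  circle with two \emph{tips}.  We separate common ends of bridges
  slightly, so that the bridges are disjoint arcs of $U$.  A
  \emph{pocket} is a disc in $U$ bounded by one side of a subpath of
  $L$ and by an arc $\lambda$, its \emph{mouth}.

  \begin{claim}\label{cl:pocket}
    Suppose that $\lambda$ misses $C_j$ and $C_{j+1}$.  Every point
    $z$ of the pocket can be reached from $\lambda$ by a curve which
    does not cross both these rows towards larger depth, nor both
    towards smaller depth.
  \end{claim}
  \begin{proof}[Subproof]
    Take a curve which crosses only the bridges separating $z$ from
    $\lambda$, once each.  If it fails, one bridge has $z$ on its left
    and another has $z$ on its right.  Both have their ends on the
    subpath which bounds the pocket, so one of them leads forward
    along it.
  \end{proof}

  \begin{claim}\label{cl:few}
    There is a small $H$ such that a ring with at least $H$ rows has
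    at most $N+3$ strands.
  \end{claim}
  \begin{proof}[Subproof]
    Suppose that there are more strands.  A bridge is \emph{trivial}
    if it is the mouth of a pocket, and the \emph{cells} are the
    pieces into which the other bridges cut $U$.  Once its pockets are
    removed, a cell meets no row in its interior.  By
    Claim~\ref{cl:pocket}, the depth thus varies by at most $5$ on any
    cell which gets more than $10$ rows away from both ends of the
    ring.

    A cell is \emph{regular} if it is a disc without tips bounded by
    two bridges and two intervals of $\bd(U)$.  Give a cell with $b$
    bridge sides and $r$ tips the index $\chi-b/2-r$.  The indices add
    up to $2-2g-3k$.  Regular cells have index $0$ and the others have
    index at most $-1/2$.  So $O(k+g)$ cells are irregular, and for a
    suitable $H$ there are $200N$ consecutive rows, away from the
    ends, whose annulus meets only regular cells.  Let $P_0$ be a
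    strand of the middle $100N$ of these rows.

    Choose a side of $P_0$.  Between the first and the last nontrivial
    bridge on this side, the cells form a strip whose opposite side is
    a subpath $P_1$ of $L$.  Repeat on the other side of $P_1$, and so
    on up to $P_{N+2}$.  Each step changes the depths of the ends, and
    the extreme depths, by at most $5$.

    Lift the strips to the universal cover of the ring.  There, each
    component of $L$ is separating.  Our nontrivial bridges join
    distinct components, as they would otherwise be mouths of pockets.
    So the $P_j$ lift to distinct components, and the lifted strips
    form a disc.  If this disc does not project injectively, it
    contains a curve which meets $L$ at most $N+3$ times and projects
    to a non contractible closed curve of the ring.  Such a curve
    meets every strand, a contradiction.

    Shrinking the disc slightly, we thus get a rectangle with $N+1$
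    columns whose bottom and top are separated by more than $2N$ rows.
    These rows contain rungs of alternating directions.  The solution
    given by Lemma~\ref{lem:grid} avoids a column between one of its
    ends and the nearest rung.  The depth changes along this part, so
    it contains an arc which lies on no row.  This contradicts
    tightness.
  \end{proof}

  A bump cuts off a disc from the ring.  Removing the discs of the
  bumps nested in it leaves a pocket.  By Claim~\ref{cl:pocket}, a
  bump of reach $r\geq3$ therefore has a nested bump of reach at least
  $r-2$.  A bump of reach $h:=H+2N+8$ would then give more than $N+3$
  strands across $H$ rows.  This proves the first two statements.

  By the first statement, every strand of $C_1,\dots,C_{h+1}$ extends
  to a strand of the whole ring.  Between these rows there is a closed
  curve which crosses each strand once and avoids the rest of $L$.
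  This curve and the corresponding one at the other end bound
  $\mathcal A$.  Finally, two consecutive rows of $\mathcal A$ contain
  bridges of opposite directions between any two consecutive strands.
  So distinct consecutive strands cannot lie on the same path.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
  Let $l(g,k)=4h$, and take a solution with the fewest arcs outside
  the rows.  It is tight.  If the ring had strands, they would be
  joined in pairs inside $C_t$, and an innermost connection would put
  two consecutive strands on the same path.  So the solution avoids
  $\mathcal A$ and the disc which it surrounds.
\end{proof}

We end this Section with a way to modify a solution.  Let $\mathcal A$
be any annulus without terminals in which $L$ consists of $K\geq1$
crossing paths.  The cyclic sequence of their directions is the
\emph{pattern}.  In the universal cover of $\mathcal A$, number the
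lifted paths consecutively, and set $f=m$ between the lifts $m-1$ and
$m$.  A \emph{potential} is an integer function on the lifted faces
such that
\begin{enumerate}[i.]
\item it increases by $K$ under the generating deck transformation;
\item its values around a vertex differ by at most one;
\item an arc with values $m$ and $m+1$ on its sides has the value
  $m+1$ on the same hand as the $m$th lift does.
\end{enumerate}
The function $f$ is a potential.  Potentials are closed under minimum,
maximum and addition of multiples of $K$.  If the pattern is constant,
we number the lifts so that $f$ is a height of $L$, and we may then
add any integer.

Suppose that, near each boundary curve, a potential equals $f$ plus
some multiple of $K$.  For $1\leq m\leq K$, consider the arcs which
separate the values $m$ and $m+1$.  These $K$ sets project to vertex
disjoint sets.  Each consists of a walk between the two ends of one of
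the $K$ paths, and of contractible closed walks.  So the potential
defines a new solution.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From the general case to few isotopy classes}
We use Schrijver's Theorem in the following form.

\begin{theorem}[\cite{Sc94,Sc15}]\label{thm:schrijver}
  Let $X$ be a family of disjoint simple curves from $s_i$ to $t_i$,
  which crosses the dual graph $m$ times.  In time polynomial in $n$
  and $m$, one can either find a solution or conclude that no solution
  is isotopic to $X$.
\end{theorem}

To obtain this form, label each arc by the word, in the free group on
$k$ letters, which $X$ writes on its dual edge.  An isotopy changes
this labelling into a homologous one.  Schrijver's cohomology
feasibility algorithm tests the homology class, and this step uses
neither planarity nor a bound on $k$.

A \emph{turn} is a curve which crosses only arcs incident with one
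vertex, so a solution crosses it at most twice.  A curve is
\emph{monotone} if all arcs cross it in the same direction.  The
\emph{middle} of a ring is the part between its rows $10h$ and
$t-10h$.

\begin{lemma}\label{lem:frame}
  In polynomial time, one can find a graph $R$ drawn in $\Sigma$ and
  $O(k+g)$ disjoint rings with at least $30h$ rows each, such that
  \begin{enumerate}[i.]
  \item $R$ contains the terminals and has $O(k+g)$ leaves and branch
    points, and $\Delta:=\Sigma\setminus R$ is a disc;
  \item $R$ meets each ring in disjoint curves, its \emph{passages},
    which cross every row once;
  \item outside the middles, $R$ is the union of a small number of
    turns and of \emph{segments}, which are monotone and cross no row.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $W_0$ consist of the face containing $s_1$.  To get $W_j$, add
  to $W_{j-1}$ all faces which share a vertex with it.  Then add all
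  faces reachable by crossing arcs only from left to right if $j$ is
  odd, and only from right to left if $j$ is even.  The arcs which
  separate $W_j$ from the other faces all have $W_j$ on the same hand,
  and this hand alternates with $j$.  So each boundary curve of a thin
  neighbourhood of $W_j$, which we say is of \emph{level} $j$, runs
  along a closed directed walk.  These curves are disjoint, and walks
  of different levels share no vertex.

  The search gives a tree rooted at $s_1$ which reaches every face.  A
  branch goes from one level to the next by a turn followed by a
  monotone curve.  If it ends outside $W_j$, it crosses the curves of
  level $j$ exactly once in total, and it meets their walks only in
  the corresponding turn.  Attach the terminals to the tree, add $2g$
  dual edges so that the complement becomes a disc, and repeatedly
  delete the leaves which are not terminals.  This gives $R$.  Mark
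  the terminals, the branch points and the ends of the added edges.

  A level curve crossed by a branch of $R$ is crossed once by a curve
  between two marked points, so it bounds no unmarked disc.  By (E),
  these curves form $O(k+g)$ classes, each spanning an unmarked
  annulus.  A branch which enters this annulus crosses all curves of
  the class, so their levels are consecutive.  Except for the first
  and last curves, the accompanying walks lie in the annulus.  Each of
  them winds once around it, and thus contains a cycle which winds in
  the same direction.  These cycles form a ring.  We keep the rings
  with at least $30h$ rows.  Each branch then has $O((k+g)h)$ levels
  outside the middles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The algorithm only outputs solutions, so we may assume that one
  exists.  To \emph{guess} something means to try all possibilities.

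  The \emph{cost} of a set of arcs is its number of crossings with the
  segments.  Let $L$ be a solution of minimum cost and, subject to
  this, with the fewest arcs outside the rows.  Since rows cost
  nothing, $L$ is tight.

  Guess the homology class of $L$ as an integer chain.  It is
  determined by the signed crossing numbers with $2g$ fixed dual
  cycles, so there are at most $(2n+1)^{2g}$ possibilities.  Compute a
  set of arcs $M$ of minimum cost in this class, subject to its
  heights around each non terminal vertex differing by at most one.
  If we write $M$ as a fixed chain plus the boundary of a function on
  the faces, this is a linear program with difference constraints,
  which has an integral optimum.  The set $L$ is feasible, so $M$
  costs no more than $L$.

  Around a vertex, entering and leaving arcs of $M$ alternate.  We can
  thus draw $M$ as disjoint oriented curves.  Locally, curves at
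  different heights pass through different vertices.  As $L$ and $M$
  are homologous, there is a function $\delta$ on $\Sigma$ which
  changes by $L\cdot\gamma-M\cdot\gamma$ along every curve $\gamma$.
  Our first goal is to control $\delta$.

  Mark the terminals and the ends of the segments.  A \emph{block} is
  a part $B$ of a segment which crosses $L$ exactly $\ell$ times.  At
  least $\ell-k$ subpaths of $L$ lead from a crossing with $B$ to the
  next one.  By (E), we can choose a small $\ell>N$ so that $N+1$ of
  them are parallel, even if one further point is marked.  They are
  the columns of an unmarked rectangle $Q(B)$ whose bottom and top run
  along the two sides of $B$.  All its columns have the same
  direction.  A segment which enters $Q(B)$ is monotone and cannot end
  there, so it crosses $Q(B)$ from side to side.

  \begin{claim}\label{cl:wall}
    If $M$ crosses $B$ at most $\mu$ times, then $Q(B)$ contains a
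    curve from its bottom to its top along which $\delta$ stays within
    $10(\ell+\mu)$ of its values on $B$.
  \end{claim}
  \begin{proof}[Subproof]
    In $Q(B)$, write $\delta=v-u$, where $v$ and $u$ are heights of
    $L$ and $M$.  The oscillation of $v$ is at most $\ell$, and that
    of $\delta$ on $B$ is at most $\ell+\mu$.  So the values of $u$ on
    the bottom and the top lie in an interval $I$ of length
    $2\ell+\mu$.  Join the bottom to the top by a curve $\omega$ which
    crosses only the components of $M\cap Q(B)$ separating its ends.

    Suppose that $u$ gets more than $2N$ away from $I$ along $\omega$.
    Then there are $2N$ heights outside $I$ which $\omega$ crosses in
    both directions.  The components crossed at these heights cannot
    end on the bottom or the top, so they contain rungs.  Taking one
    rung per height, we get disjoint rungs, $N$ in each direction.
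    Let $L'$ be given by Lemma~\ref{lem:grid}.  Inside $Q(B)$, each
    path of $L'$ crosses each piece of a segment once, as a column
    does.  Outside, $L'$ is contained in $L$ and loses a crossing with
    $B$.  So $L'$ is cheaper than $L$, a contradiction.
  \end{proof}

  We call such a curve a \emph{wall} of $B$.

  \begin{claim}\label{cl:segment}
    The oscillation of $\delta$ on each segment is small.
  \end{claim}
  \begin{proof}[Subproof]
    Orient the segments so that $\delta$ goes up at the crossings with
    $L$ and down at those with $M$.  The total increase along all
    segments is nonnegative, since $M$ costs no more than $L$.  It is
    thus enough to bound the increase along a part $b$ of a segment.

    Let $b$ start at $x_0$, which we mark, and let $\delta(x_0)=0$.
    Suppose that $\delta$ reaches $1000r\ell$ on $b$.  For $1\leq
    j\leq r$, let $x_j$ be the first point with
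    $\delta(x_j)=1000j\ell$.  Let $B_j^+$ be the part of $b$ which
    ends at $x_j$ and crosses $L$ exactly $3\ell$ times, and let $B_j$
    be its middle block.  As $\delta(x_j)$ is the largest value so
    far, $M$ crosses $B_j^+$ at most $3\ell$ times.  Close a wall of
    $B_j$ along $B_j$ to get a simple closed curve $\omega_j$.  On
    $\omega_j$ and $B_j^+$, the function $\delta$ stays within
    $50\ell$ of $1000j\ell$.

    If $Q(B_j)$ meets $B_i$, then $B_i^+$ crosses it from side to side
    and meets $\omega_j$, so $i=j$.  It follows that the sets
    $Q(B_j)\cup B_j$ are disjoint, since two overlapping columns would
    bring an end of one into the other.  Follow alongside a column of
    $Q(B_j)$ and close up along $B_j$.  This gives a simple closed
    curve $c_j$ which is homotopic to $\omega_j$ in $Q(B_j)\cup B_j$.
    It crosses $L$ at least once and at most $\ell$ times, always in
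    the same direction.  In particular, it bounds no unmarked disc.

    By (E), if $r$ exceeds some small number, five of the $c_j$ are
    parallel.  In the annulus $Z$ which they span, $L$ consists of
    $K\leq\ell$ crossing paths with a constant pattern.  The three
    inner curves $\omega_j$ lie in $Z$.  Start from the central one,
    $\omega_j$, at $B_j$, and follow $b$ backwards.  Since $x_0\notin
    Z$, we meet one of its two neighbours, and we let $\omega_i$ be
    the first one met.  By the choice of $x_j$, we have $i<j$.  So a
    piece $\rho$ of $b$ crosses the annulus $Z'$ from $\omega_i$ to
    $\omega_j$, and $L\cdot\rho\geq900\ell$.  The height of $L$ varies
    by at most $2\ell$ along any part of $\omega_i$ or $\omega_j$.
    Hence every piece $\rho'$ of a segment which crosses $Z'$,
    oriented from $\omega_i$ to $\omega_j$, satisfies
    $L\cdot\rho'>K$.

    In the cover of $Z$, write $\delta=f-u$.  The height $u$ of $M$ is
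    a potential.  Let $c=(1000i+400)\ell$.  The potential
    \[
      \max\bigl(f-K,\ \min(f,\ u+c)\bigr)
    \]
    equals $f$ near $\omega_i$ and $f-K$ near $\omega_j$.  We use it
    in $Z'$, and extend it by $f$ and $f-K$ to the rest of $Z$.  In
    the resulting solution, each piece $\rho'$ loses at least $K$
    crossings, and no other piece of a segment gains any.  This
    contradicts the choice of $L$.
  \end{proof}

  We now estimate the height $v$ of $L$ on the disc $\Delta$.  Each
  segment gives two \emph{sides} of $\Delta$, and these divide the
  rest of $\bd(\Delta)$ into a small number of other sides.  A
  \emph{chord} of $L$ or $M$ is a component in $\Delta$ with ends on
  $\bd(\Delta)$.  It is \emph{active} if one of its ends is on a
  segment.  Let $v'$ and $u'$ be heights of the active chords of $L$
  and $M$.  The algorithm knows $u'$.  Let $\Delta_0$ be $\Delta$
  minus the part of each ring between its rows $8h$ and $t-8h$.

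  \begin{claim}\label{cl:outer}
    On each component of $\Delta_0$, the oscillation of $v-u'$ is
    small.
  \end{claim}
  \begin{proof}[Subproof]
    Group the active chords of $L$ into \emph{bands} according to the
    sides on which they start and end.  The number of bands is small,
    and the chords of a band are consecutive along a segment.  Divide
    their ends on this segment into blocks and a remainder of less
    than $\ell$ ends.  By Claim~\ref{cl:segment}, $M$ crosses each
    block a small number of times.  For each block, follow a wall from
    the block along the band until it first meets $\bd(\Delta)$.
    These arcs are disjoint, and they cut $\Delta$ into regions.

    A region is bounded by at most two walls from each band, and it
    meets at most $3\ell$ chords from each band.  It also meets only a
    small number of active chords of $M$.  Indeed, such a chord either
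    ends on a segment in the region or crosses one of its walls.
    Claim~\ref{cl:segment} bounds the number of chords of the first
    kind.  For the second kind, the height of $M$ has small
    oscillation along a wall, while the chords which end on a given
    side coming from a segment have distinct heights.

    So $v'-u'$ has small oscillation on each region.  It also has
    small oscillation on each side coming from a segment, where it
    varies as $\delta$ does.  Two regions separated by a wall touch a
    common such side, and the number of sides is small.  Hence $v'-u'$
    has small oscillation on $\Delta$.

    It remains to see that few inactive chords of $L$ meet $\Delta_0$.
    A small number of them end at a terminal or on a turn outside the
    middles.  Each of the others contains a strand of the rows
    $8h,\dots,10h$, counted from one end of a ring.  So
    Lemma~\ref{lem:ring} bounds their number.
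  \end{proof}

  We turn to the rings.  Consider one of them, with the annulus
  $\mathcal A$ of Lemma~\ref{lem:ring}.  We guess its number $K\leq h$
  of strands.  If $K=0$, then $L$ avoids $\mathcal A$ and there is
  nothing to do.  Otherwise we guess the pattern.

  This is possible because the number of patterns which can occur is
  small.  Indeed, cut $\Sigma$ along a boundary curve of $\mathcal A$.
  No piece of $L$ cuts off a disc without terminals, since an
  innermost one would put consecutive strands on the same path.  By
  (E), the pieces without a terminal form $O(k+g)$ parallel classes.
  Give the sizes of the classes, the order of their ends and of the
  terminal pieces on both sides of the curve, and the offset between
  the two sides.  We can then trace the paths and recover the pattern.

  Let $\mathcal A'$ be the part of the ring between the rows $4h$ and
  $t-4h$.  Its \emph{collars} are the parts before the row $5h$ and
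  after the row $t-5h$.

  \begin{claim}\label{cl:ring}
    We can compute a potential $\varphi_0$ on $\mathcal A'$ such that
    some potential $\varphi$ is within a small distance of $\varphi_0$
    everywhere, and equals $f$ plus a multiple of $K$ on each collar.
  \end{claim}
  \begin{proof}[Subproof]
    We first compute, on each lifted collar, a function $F$ which
    increases by $K$ under the deck transformation and such that $f-F$
    has small oscillation.  If the pattern is constant, $f$ is the
    height of $L$.  We then apply Claim~\ref{cl:outer} to the $O(k+g)$
    pieces into which the passages cut the collar.

    If the pattern is not constant, a monotone curve in $\mathcal A$
    crosses $L$ less than $K$ times.  Cut the part between the rows
    $h+1$ and $10h$ along one passage to get a disc.  A component of
    $L$ in this disc which meets the collar either ends on the passage
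    or contains a strand of the rows $h+1,\dots,4h$ or $5h,\dots,10h$.
    The number of such components is small, so $f$ has small
    oscillation on the cut collar.  We take for $F$ the number of the
    sheet multiplied by $K$.  The other collar is symmetric.

    Let $\varepsilon$ be a small number which exceeds these
    oscillations by at least $K$.  We look for an integer $\theta$ and
    a potential $\varphi_0$ with $|\varphi_0-F|\leq\varepsilon$ on the
    first collar and $|\varphi_0-F-\theta|\leq\varepsilon$ on the
    second.  A translate of $f$ qualifies, and we can try all relevant
    $\theta$.  Apart from these bounds, each constraint reads
    $\varphi_0(y)\leq\alpha(\varphi_0(x))$ with $\alpha$
    nondecreasing.  So we start from upper bounds and lower violating
    values until all constraints hold or a lower bound fails.  All
    values lie in a range polynomial in $n$ and $\varepsilon$.

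    Translate $f$ so that $|f-\varphi_0|\leq2\varepsilon$ on the first
    collar.  For some $\theta'$, we have
    $|f+\theta'-\varphi_0|\leq2\varepsilon$ on the second.  Let
    $c\geq2\varepsilon$ be a small multiple of $K$.  If
    $|\theta'|\leq3c$, set $\varphi'=f$.  If $\theta'>3c$, let $d$ be
    the largest multiple of $K$ with $d\leq\theta'-2c$, and set
    \[
      \varphi'=\max\bigl(f,\ \min(\varphi_0-c,\ f+d)\bigr).
    \]
    This equals $f$ on the first collar and $f+d$ on the second.  The
    case $\theta'<-3c$ is symmetric.  In all cases
    $|\varphi'-\varphi_0|\leq4c$ on both collars, and we take
    $\varphi=\max(\varphi_0-4c,\min(\varphi',\varphi_0+4c))$.
  \end{proof}

  In each ring, replace $L$ by the level curves of $\varphi$.  We get
  a family $L^*$ of disjoint curves.  It consists of contractible
  closed curves and of a family $L'$ which is isotopic to a solution.
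  By the bound on bumps, the closed curves do not reach the rows $4h$
  and $t-4h$.  We shall list candidates for the isotopy class of $L'$.

  In $\mathcal A'$, the height of $L^*$ is obtained from $\varphi$ by
  summing the signs of the pattern, so $\varphi_0$ gives it up to a
  constant and a small error.  Outside the rows $5h,\dots,t-5h$ of all
  rings, Claim~\ref{cl:outer} does the same on each component.  We
  have thus covered $\Delta$ by polynomially many overlapping pieces.
  Matching the constants gives the height of $L^*$ on $\Delta$ up to a
  small error.  The jump of this height across an edge of $R$ is
  constant along the edge, and we know it up to a small error.  We
  guess these $O(k+g)$ jumps exactly.

  Now replace each terminal by a tiny hole, and let $\Sigma^\circ$ be
  the resulting surface.  We have a function $V$ on the lifted faces
  of the universal cover of $\Sigma^\circ$ which is everywhere within
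  a small number $\eta$ of the height of $L^*$.

  Next, we compute a homeomorphism $\Phi$.  In each ring whose pattern
  is not constant, $\Phi$ twists along a central row so that
  $\varphi_0$ changes by less than $K$ along the part of one passage
  in $\mathcal A'$.  Since $\varphi_0$ is close to $F$ on the collars,
  $\varphi$ then changes by a small amount along every twisted
  passage.  Such a passage is therefore homotopic to a curve with a
  small number of crossings with $L'$.  If the pattern is constant, a
  passage is homotopic to a curve whose crossings all have the same
  sign.  The rest of $R$ consists of a small number of segments and
  turns.  So every edge of $\Phi(R)$ is homotopic to a curve whose
  crossings with $L'$ change sign a small number of times.

  Choose $O(k+g)$ disjoint arcs which cut $\Sigma^\circ$ into
  hexagons, each homotopic to a walk of length polynomial in $k+g$
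  along the edges of $R$ and the holes.  To do so, first cut
  $\Sigma^\circ$ into a disc by arcs which follow $R$, then add
  diagonals.  For the image $e$ of such an arc under $\Phi$, let
  $i(e)$ be the least number of crossings of $L'$ with a curve
  homotopic to $e$, the ends being fixed.  Removing bigons creates no
  sign change.  So the crossings of an optimal curve form at most $a$
  runs of equal signs, where $a$ is small.

  \begin{claim}\label{cl:string}
    We can compute $i(e)$ up to a small error.
  \end{claim}
  \begin{proof}[Subproof]
    Consider a dual walk homotopic to $e$, lifted to a sequence of
    faces $x_0,\dots,x_m$, and integers $y_j$ with
    $|y_j-V(x_j)|\leq\eta+1$.  Let $\nu$ be the minimum of
    $\sum|y_j-y_{j-1}|$ over all such choices.

    Take an optimal curve which avoids the closed curves of $L^*$, and
    let $y$ be the height of $L^*$ along it.  Where it passes close to
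    a vertex, go around the vertex and keep $y$ within the two heights
    found there.  This shows that $\nu\leq i(e)$.  Conversely, every
    walk crosses, in order, the lifts of $L'$ which separate its ends.
    It thus visits the heights at the ends of the runs in order, and
    $\nu\geq i(e)-a(4\eta+4)$.

    To compute $\nu$, take the pairs $(x,y-V(x))$ as states, with $x$
    now a face of $D$.  Label each step by the word which it
    contributes in the free group $\pi_1(\Sigma^\circ)$.  We want a
    shortest walk whose label reduces to a given word.  This is a
    shortest path problem with a context-free constraint, which can be
    solved in polynomial time~\cite{BJM}.
  \end{proof}

  We guess all the numbers $i(e)$ exactly.  Up to isotopy, $L'$
  crosses each $e$ exactly $i(e)$ times and forms no bigon with it.  A
  hexagon has at most three terminals on its boundary, so these
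  numbers leave a bounded number of ways to fill it.  We guess one for
  each hexagon, and apply Theorem~\ref{thm:schrijver} to the resulting
  curves.  For the right guesses, this finds a solution.

  Apart from the homology class, we made $O(k+g)$ guesses, each among
  a small number of possibilities.  All other steps are polynomial in
  $n$ and in small numbers.  This gives the announced running time.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The proof for discs with strips}\label{sec:strips}
It remains to prove Theorem~\ref{thm:strips}.  We need two known
results.

A word equation $U=W$, with letters and variables, is \emph{regular}
if each variable occurs at most once on each side.  Day and
Manea~\cite{DM} proved that the graph of Nielsen transformations of a
regular equation has polynomial diameter.  Undoing one transformation
multiplies the length of a solution by at most a constant, so their
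result has the following consequence.

\begin{theorem}[\cite{DM}]\label{thm:dm}
  There is a polynomial $q$ such that every solvable regular word
  equation of length $m$ has a solution in which both sides have
  length at most $2^{q(m)}$.
\end{theorem}

\begin{theorem}[\cite{GHR}]\label{thm:ghr}
  Let $\Gamma$ be a family of disjoint arcs in a surface $\Omega$,
  with ends on $\bd(\Omega)$.  Let $P$ be a non separating arc whose
  ends lie on $\bd(\Omega)$ and avoid those of $\Gamma$.  There are
  disjoint arcs, with the same pairs of ends as $\Gamma$, each of
  which meets $P$ at most twice.
\end{theorem}

As in~\cite{Ma}, we apply Theorem~\ref{thm:ghr} to a disc with $s$
strips attached.  We redraw the arcs, cut one strip across, and
repeat.  Each cut at most triples the number of arcs.  So $K$ disjoint
arcs with ends on the boundary of the disc can be redrawn to cross the
strips at most $3^sK$ times in total.

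An \emph{excursion} is a component of $X\setminus Q$ with both ends on
$Q$.  A \emph{strip} is a parallel class of excursions, the terminals
being marked, and its \emph{size} is its number of excursions.  The
excursions of a strip are consecutive on $\bd(Q)$ at each of its ends.

Suppose that there are $s$ strips, of sizes $a_1\leq\dots\leq a_s$.
Set $K_j=k+a_1+\dots+a_j$.  Given $j<s$, we call the first $j$ strips
\emph{thin} and the others \emph{thick}.  Inside the union of $Q$ and
the thick strips, $X$ consists of at most $K_j$ arcs, the
\emph{routes}.  The number of components of $X\cap Q$ is the number of
routes plus the total size of the thick strips, and it is at most
$K_s$.

\begin{lemma}\label{lem:oneway}
  There is a small number $N_1$ such that, if $Q$ is a rectangle for
  $X$ whose columns all go upwards, then $X$ has a rerouting in $Q$
  with at most $N_1$ curves.
\end{lemma}
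\begin{proof}
  Replace $X$ by the result of a rerouting with the fewest curves.
  These curves are again upward columns.  Every excursion leads from
  the top to the bottom.  Those which cut off an unmarked disc go
  around a side of $Q$ and form at most two strips, so $s=O(k+g)$ by
  (E).  Since $\Sigma$ is orientable, each strip preserves the order
  from left to right.

  Fix $j<s$.  The bottom is divided into the ends of the thick strips
  and at most $s+1$ intervals in which routes start.  The top is
  divided in the same way, with intervals in which routes finish.
  Follow two routes which start next to each other in the same
  interval.  Either they stay adjacent until they finish together, or
  they separate at one of the at most $2s$ division points of the top.
  Tracing backwards, we see that each division point separates at most
  one such pair.  So the routes form at most $3s+1$ \emph{ribbons},
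  each made of routes which stay side by side throughout.

  Take a variable for each thick strip and a letter for each ribbon.
  Let $U$ list the thick strips and the finishing ribbons in their
  order along the top.  Let $W$ list the thick strips and the starting
  ribbons in their order along the bottom.  The equation $U=W$ is
  regular and has length $O(s)$.  It is solved by giving each variable
  the sequence of ribbons which run through its strip.  By
  Theorem~\ref{thm:dm}, it has a solution of length at most some small
  $\Lambda$.

  Draw this solution with one column for each position, and join
  corresponding positions of the two occurrences of each variable
  through its strip.  The curve which starts at a letter of $W$
  carries that letter all along, so it finishes at the same letter of
  $U$.  Discard the closed curves, and replace each remaining curve by
  as many parallel copies as its ribbon has routes.  We obtain routes
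  with the old ends which use each thick strip at most $\Lambda K_j$
  times.

  If $a_{j+1}>\Lambda K_j$, we can choose old excursions for these
  passages through the strips, and we get a rerouting with fewer
  curves.  Hence $K_{j+1}\leq(1+\Lambda)K_j$ for every $j<s$, and
  $K_s\leq k(1+\Lambda)^s$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strips}]
  Replace $X$ by the result of a rerouting with the fewest curves.  No
  excursion cuts off an unmarked disc, because an innermost one could
  be pushed into $Q$.  So $s=O(k+g)$ by (E).

  \begin{claim}
    Among any $N_1+1$ consecutive excursions of a strip, both
    directions occur.
  \end{claim}
  \begin{proof}[Subproof]
    If not, $X$ leaves $Q$ at $N_1+1$ consecutive points.  Apply
    Lemma~\ref{lem:oneway} to a thin rectangle inside $Q$ along these
    points.  The result is a rerouting in $Q$ which no longer uses one
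    of them, and which therefore has fewer curves.
  \end{proof}

  A strip of size $(N_1+1)m$ thus contains every sequence of $m$
  directions as a subsequence.  Suppose that
  $a_{j+1}>(N_1+1)3^sK_j$ for some $j<s$.  Redraw the routes so that
  they cross the thick strips at most $3^sK_j$ times in total, and
  orient each new route as the old one with the same ends.  In each
  thick strip, we can choose old excursions with the required
  directions in the required order.  This gives a rerouting with fewer
  curves, a contradiction.

  Hence $K_{j+1}\leq\bigl(1+(N_1+1)3^s\bigr)K_j$ for every $j<s$.  The
  number of curves is at most
  $K_s\leq k\bigl(1+(N_1+1)3^s\bigr)^s$, which is small.
\end{proof}

\end{document}
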